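# An exact criterion for the cavity formula for maximum weight independent sets in sparse random graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gamarnik, Nowicki and Swirszcz computed the maximum weight of an independent set in sparse Erdős–Rényi and random regular graphs with i.i.d. atomless weights, assuming that the square of a certain distributional map has a unique fixed point. We replace this sufficient condition by a necessary and sufficient one: their formula is correct if and only if an explicit Hankel operator has norm at most 1. The result covers the critical case, every integrable weight law (with or without atoms), and every degree distribution of finite variance. For exponential weights the formula therefore fails for every mean degree $c>2e$ and every regular degree $r\ge5$. For some other degree distributions it holds although their uniqueness condition fails.

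## 1. Introduction

### 1.1 Setting

Let $D$ be a nonnegative integer random variable with $d=\mathbb ED>0$ and $\mathbb ED^2<\infty$. Let $G_n$ be a uniformly random simple graph with prescribed degrees $d_1,\dots,d_n$. We assume that their empirical law converges to the law of $D$ and that $\sum_v d_v^2=O(n)$. This includes the random $r$-regular graph. By conditioning on the degrees, all our results also apply to $G(n,c/n)$, with $D\sim\mathrm{Pois}(c)$.

The vertices carry independent copies of a weight $W\ge0$ with $\mathbb EW<\infty$. Let $\alpha_n$ be the maximum weight of an independent set in $G_n$. We write "whp" for "with probability tending to 1".

Define $\hat D$ by $\mathbb P(\hat D=k)=(k+1)\mathbb P(D=k+1)/d$. Given a law $F$ on $[0,\infty)$, let $B,B_1,B_2,\dots$ have law $F$, and put $S_k=B_1+\dots+B_k$. The variables $W,D,\hat D,B,B_1,\dots$ are independent. Set

$$TF=\text{law of }(W-S_{\hat D})_+,\qquad \Phi(F)=\mathbb E(W-S_D)_++\frac d2\,\mathbb E(B_1\wedge B_2).$$

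The map $T$ is weakly continuous and preserves the compact convex set of laws stochastically dominated by that of $W$. It therefore has a fixed point. At a fixed point (see §2),

$$\Phi(F)=\mathbb E\Big[W\Big(\mathbf 1\{W>S_D\}+\tfrac12\mathbf 1\{W=S_D\}\Big)\Big].\tag{1}$$

### 1.2 Previous results

The main theorem of Gamarnik, Nowicki and Swirszcz [GNS] concerns $G(n,c/n)$ and random regular graphs. It says that if $W$ is atomless and $T^2$ has a unique fixed point $F$, then $\alpha_n/n\to\Phi(F)$. For exponential weights the hypothesis holds exactly when $c\le2e$, respectively $r\le4$. The theorem says nothing about $\alpha_n$ when uniqueness fails, and ties prevent its proof from covering weights with atoms.

That paper has a parallel theorem for matchings. This part has since been settled in great generality by Enriquez, Liu, Ménard and Perchet [ELMP] and by Kang and Liu [KL], so we consider only independent sets. For these, the closest results are the following.

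- **Exact values.** For $W\equiv1$, the limit is known for $c\le e$ by Karp and Sipser [KS], and for large $r$ by Ding, Sly and Sun [DSS]. Gamarnik, Goldberg and Weber [GGW] proved correlation decay on bounded-degree graphs for particular weight laws.
- **Interpolation.** This method gives existence of the limiting independence ratio [BGT, S] and replica upper bounds [FL, PT, LO].
- **Variational formulas.** Infinite-dimensional formulas are known for broad classes of diluted models [CP], most recently the Mézard–Parisi formula [O, P]. They do not identify when the replica symmetric value, here $\Phi(F)$, is the answer.
- **Predictions.** For $W\equiv1$, the nonrigorous cavity method predicts that $\Phi(F)$ is exact up to a linear stability threshold. See Weigt and Hartmann [WH] for $G(n,c/n)$, and Takabe and Hukushima [TH] for general degrees.

### 1.3 New results

For a fixed point $F$, define a finite measure on $\mathbb R$ and an operator on $L^2(0,\infty)$ by

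$$\rho(\cdot)=\mathbb E\big[\hat D\,\mathbf 1\{W-S_{\hat D-1}\in\cdot\}\big],\qquad (Hg)(t)=\int g(z-t)\,\rho(dz).$$

Throughout, functions on $(0,\infty)$ or $(0,\infty)^2$ are extended by zero. Each map $g\mapsto g(z-\cdot)$ is a self-adjoint contraction of $L^2(0,\infty)$. Hence $H$ is self-adjoint, preserves nonnegativity, and satisfies

$$\lambda(F):=\|H\|\le\mathbb E\hat D<\infty .$$

For $G(n,c/n)$ the operator is simply $Hg(t)=c\,\mathbb Eg(B-t)$.

**Theorem 1.** *Let $F$ be any fixed point of $T$.*

*(a) If $\lambda(F)\le1$, then $\alpha_n/n\to\Phi(F)$ in probability. If moreover $W$ is atomless, the fraction of vertices in the optimal set converges in probability to $\mathbb P(W>S_D)$.*

*(b) If $\lambda(F)>1$, there is $\gamma>0$, depending only on $F$ and the laws of $W$ and $D$, such that $\alpha_n/n\le\Phi(F)-\gamma$ whp.*

*(c) If $T^2$ has a unique fixed point, then $\lambda(F)\le1$.*

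Parts (a) and (c) contain the independent set theorem of [GNS] and extend it to atoms and to general degrees. Part (b) shows that the hypothesis of (a) cannot be weakened for any weight law or degree law.

The criterion is explicit for memoryless weights. Let $\varphi$ and $\hat\varphi$ be the generating functions of $D$ and $\hat D$.

**Corollary 2.** *Let $W$ be exponential, and put $\theta=2$. Alternatively, let $W$ be geometric on $\{1,2,\dots\}$ with $\mathbb P(W>k)=a^k$ and $0\le a<1$, and put $\theta=1+a$. Let $q\in[0,1]$ be the unique solution of $\theta q=\hat\varphi(1-q)$. Then*

$$\frac{\alpha_n}{n}\to\mathbb EW\Big(\varphi(1-q)+\frac{d\theta q^2}{2}\Big)\ \text{ in probability}\quad\Longleftrightarrow\quad\hat\varphi'(1-q)\le\theta .$$

*Otherwise $\alpha_n/n$ is whp smaller than this value by a positive constant. For $G(n,c/n)$ the condition is $c\le\theta e$. For $r$-regular graphs, $r\ge2$, it is $r(1-1/r)^{r-1}\le\theta$.*

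Thus the exponential-weight formulas of [GNS] do not extend to any $c>2e$ or any $r\ge5$. The case $a=0$, that is $W\equiv1$, proves the prediction of [TH] for all degree laws of finite variance.

The hypothesis of (a) is strictly weaker than uniqueness for $T^2$, even for exponential weights.

**Example 3.** *Let half the vertices have degree 20 and half have degree 200, with $\mathrm{Exp}(1)$ weights. Then $T^2$ has several fixed points, but Theorem 1(a) applies and $\alpha_n/n\to0.371\ldots$.*

The bipartite double cover of this graph has the same local limit. With i.i.d. $\mathrm{Exp}(1)$ weights, its optimum is at least $1/2-o(1)$ per vertex. So no argument that uses only the local limit, as that of [GNS] does, can prove Theorem 1(a).

We do not compute the limit when all fixed points have $\lambda>1$. We also leave open whether (c) has a converse for Poisson degrees or constant degree $r\ge3$.

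**Method.** For (b), we perturb a one-step replica symmetry breaking bound in a direction built from $H$. For (a), we resample a small fraction of the cavity messages. This preserves their law and makes the recursion contract. Ties are then resolved by solving a 2-SAT instance, whose implication chains are also controlled by $H$. The idea that a linearized operator decides whether a tree recursion is determined by its innovations ("endogeny" [AB]) appears, for finite state spaces, in Warren [W].

## 2. Preliminaries

Under our assumptions the configuration model is simple with probability bounded away from zero [J]. It therefore suffices to prove whp statements for the configuration model, which we do from now on. A vertex with a loop may not belong to an independent set.

To prove (1), let $\iota(x)=\mathbf 1\{x>0\}+\frac12\mathbf 1\{x=0\}$. By size-biasing,

$$\mathbb E[W\iota(W-S_D)]=\mathbb E(W-S_D)_++d\,\mathbb E[B\,\iota(W-S_{\hat D}-B)].$$

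When $B>0$, we may replace $W-S_{\hat D}$ by its positive part, which has law $F$. The last term is thus $d\,\mathbb E[B_1\iota(B_2-B_1)]=\frac d2\mathbb E(B_1\wedge B_2)$.

Let $J(a,b)$ denote the open interval between $a$ and $b$, and let $|\cdot|$ denote length. We shall use the identity

$$J\big((z-a)_+,(z-b)_+\big)=\big(z-J(a,b)\big)\cap(0,\infty).\tag{2}$$

## 3. An upper bound

Let $Q$ be a law of pairs $\mathbf b=(b^+,b^-)\in[0,\infty)^2$ with finite means. Take i.i.d. pairs $\mathbf b_i\sim Q$ and independent uniform signs $\sigma_i$. Write $\mathbb E_\sigma$ for the average over the signs only. For $y>0$ put

$$X=\Big(W-\sum_{i\le D}b_i^{\sigma_i}\Big)_+,\qquad Y=b_1^{\sigma_1}\wedge b_2^{\sigma_2},$$

$$\Phi_y(Q)=\frac1y\mathbb E\log\mathbb E_\sigma e^{yX}-\frac d{2y}\mathbb E\log\mathbb E_\sigma e^{-yY}.$$

If $b^+=b^-$ has law $F'$, then $\Phi_y(Q)=\Phi(F')$.

**Proposition 4.** *For all such $Q$ and all $y,\varepsilon>0$, we have $\alpha_n/n\le\Phi_y(Q)+\varepsilon$ whp.*

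This is a zero-temperature, weighted form of the bounds in [FL, PT, LO]. We give a direct proof, using the random walk interpolation of Salez [S].

*Proof.* Replacing $W$ by $W\wedge L$ does not increase $\Phi_y$, and it lowers $\alpha_n$ by at most $\sum_v(W_v-L)_+$. So we may assume $W\le L$. Changing one weight or switching two edges then changes $\alpha_n$ by at most $2L$. By Azuma's inequality it suffices to bound $\mathbb E\alpha_n$.

Let $N=\sum_vd_v$, so that $N/n\to d$. For $2j+k\le N$, form $j$ edges from uniformly chosen half-edges. Then *pin* $k$ further uniformly chosen half-edges $h$, by giving each an independent pair $\mathbf b_h\sim Q$. The remaining half-edges are *free*. Given signs on the pinned half-edges, let

$$M(\sigma)=\max_{I}\sum_{v\in I}\Big(W_v-\sum_{h\text{ pinned at }v}b_h^{\sigma_h}\Big),$$

where $I$ ranges over the independent sets of the $j$-edge graph. Put

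$$f(j,k)=\frac1y\mathbb E\log\mathbb E_\sigma e^{yM(\sigma)}.$$

Then $f\ge0$, $f(j,0)\ge\mathbb E\alpha_n$, and

$$f(0,N)=\frac ny\,\mathbb E\log\mathbb E_\sigma e^{yX}+o(n).\tag{3}$$

Fix a configuration with $\ell=N-2j-k\ge2$ free half-edges. Let $m_v(\sigma)\in[0,L]$ be the decrease in $M(\sigma)$ caused by forbidding $v$. Adding an edge $uv$ forbids at least one of its ends, so it lowers $M$ by $m_u\wedge m_v$. Lowering the weight of $v$ by $b\ge0$ lowers $M$ by $m_v\wedge b$.

Let $a$ be either a free half-edge at a vertex $v$, or a pair $\mathbf b$. For a further sign $\tau$, set $m_a(\sigma,\tau)=m_v(\sigma)$ in the first case and $m_a(\sigma,\tau)=b^\tau$ in the second. Let $\mathbb E^*$ be the average over $\sigma$ with weights proportional to $e^{yM(\sigma)}$. Define

$$K(a,a')=-\frac1y\log\mathbb E^*\mathbb E_{\tau,\tau'}\exp\big(-y\,[m_a(\sigma,\tau)\wedge m_{a'}(\sigma,\tau')]\big).$$

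Joining $h$ to $h'$ lowers $y^{-1}\log\mathbb E_\sigma e^{yM}$ by $K(h,h')$. Pinning $h$ with $\mathbf b$ lowers it by $K(h,\mathbf b)$. Both quantities lie in $[0,L]$. Moreover,

$$\mathbb EK(\mathbf b_1,\mathbf b_2)=\kappa:=-y^{-1}\mathbb E\log\mathbb E_\sigma e^{-yY}\ge0.$$

We have $K=-y^{-1}\log(1-C)=y^{-1}\sum_{p\ge1}C^p/p$, where

$$C(a,a')=\mathbb E^*\int_0^\infty ye^{-ys}\,\mathbb P_\tau(m_a>s)\,\mathbb P_\tau(m_{a'}>s)\,ds .$$

This is a Gram kernel, and so is each of its pointwise powers. Hence, for independent uniform free half-edges $h,h'$,

$$2\,\mathbb EK(h,\mathbf b)\le\mathbb EK(h,h')+\kappa .$$

Conditioning on $h\ne h'$ changes the right side by at most $L/\ell$. Averaging over the configuration and rearranging gives

$$f(j,k+1)\ge\frac{f(j,k)+f(j+1,k)}2-\frac\kappa2-\frac L{2\ell}.\tag{4}$$

Let $\ell_0=\lceil N^{2/3}\rceil$. Start a walk at $(0,N-\ell_0)$ that moves from $(j,k+1)$ to $(j,k)$ or $(j+1,k)$ with equal probabilities. The number of free half-edges performs a simple random walk started at $\ell_0$. Stop when no pinned half-edges remain, or when at most $\ell_0/2$ half-edges are free. There are at most $N$ steps. By Kolmogorov's inequality, the second stopping event has probability at most $4N/\ell_0^2=o(1)$. Summing (4) along the walk gives

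$$f(0,N-\ell_0)\ge(1-o(1))\,\mathbb E\alpha_n-N\kappa/2-NL/\ell_0 .$$

Since $f(0,N-\ell_0)\le f(0,N)+L\ell_0$, the claim follows from (3). ∎

## 4. The unstable case: proof of Theorem 1(b)

Fix $F=TF$. By Proposition 4, it suffices to find $Q$ and $y$ with $\Phi_y(Q)<\Phi(F)$.

Let $\mathcal Q$ be the convex set of pair laws with both marginals equal to $F$ and with $|b^+-b^-|$ bounded. For $Q\in\mathcal Q$, write $J_i=J(b_i^+,b_i^-)$ and

$$P_Q(s,t)=\mathbb P(s\in J_1,\ t\in J_1).$$

On $L^2((0,\infty)^2)$, define the bounded self-adjoint operator

$$(AP)(s,t)=\int P(z-s,z-t)\,\rho(dz).$$

By Fubini's theorem,

$$\|P_Q\|^2=\mathbb E|J_1\cap J_2|^2<\infty,\qquad\langle P_Q,AP_Q\rangle=\int\mathbb E|J_1\cap(z-J_2)|^2\,\rho(dz).\tag{5}$$

**Lemma 5.** *If some $Q\in\mathcal Q$ satisfies $\langle P_Q,AP_Q\rangle>\|P_Q\|^2$, then $\Phi_y(Q')<\Phi(F)$ for some $Q'\in\mathcal Q$ and $y>0$.*

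*Proof.* For every $Q'\in\mathcal Q$, as $y\downarrow0$,

$$\Phi_y(Q')=\Phi(F)+\frac y2\Psi(Q')+o(y),\qquad\Psi(Q')=\mathbb E\operatorname{Var}_\sigma X-\frac d2\,\mathbb E\operatorname{Var}_\sigma Y .$$

Indeed, if $|b^+-b^-|\le L$, Hoeffding's lemma gives $0\le\log\mathbb E_\sigma e^{y(X-\mathbb E_\sigma X)}\le y^2D^2L^2/8$, and similarly for $Y$. So dominated convergence applies. It remains to find $Q'$ with $\Psi(Q')<0$.

Define $Q_\varepsilon\in\mathcal Q$ as follows. Sample $\mathbf b\sim Q$. With probability $\varepsilon$ keep it, and otherwise replace it by $(b^\tau,b^\tau)$ for a uniform sign $\tau$. Passing from $Q$ to $Q_\varepsilon$ amounts to conditioning on each sign independently with probability $1-\varepsilon$.

Let $X$ and $Y$ now be built from $Q$, and let $\hat X(\Lambda)$ be the Fourier–Walsh coefficients of $X$ as a function of the signs. The first term of $\Psi(Q_\varepsilon)$ equals

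$$\mathbb E\sum_\Lambda\hat X(\Lambda)^2\big(1-(1-\varepsilon)^{|\Lambda|}\big)=\varepsilon\,\mathbb E\sum_i(\partial_iX)^2-\varepsilon^2\,\mathbb E\sum_{i<j}(\partial_i\partial_jX)^2+o(\varepsilon^2).$$

Here $\partial_i$ is half the difference between the values at $\sigma_i=+$ and $\sigma_i=-$. The expansion holds by dominated convergence, because $0\le\varepsilon k-1+(1-\varepsilon)^k\le\varepsilon^2\binom k2$ and $\mathbb ED^2<\infty$. The same expansion holds for $Y$.

*Terms of order $\varepsilon$.* We have $|(z-b_1^+)_+-(z-b_1^-)_+|=|J_1\cap(0,z_+)|$. Size-biasing and $TF=F$ therefore give

$$\mathbb E\sum_i(\partial_iX)^2=\frac d4\,\mathbb E|J_1\cap(0,B)|^2=\frac d2\,\mathbb E\big[(\partial_1Y)^2+(\partial_2Y)^2\big].$$

So these terms cancel in $\Psi(Q_\varepsilon)$.

*Terms of order $\varepsilon^2$.* For $a,b\ge0$,

$$a\wedge b=\int_0^\infty\mathbf 1\{t<a\}\mathbf 1\{t<b\}\,dt,\qquad(z-a-b)_+=\int_0^\infty\mathbf 1\{t>a\}\mathbf 1\{z-t>b\}\,dt .$$

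Hence $4|\partial_1\partial_2Y|=|J_1\cap J_2|$. Likewise, on $\{D\ge2\}$ we have $4|\partial_1\partial_2X|=|J_1\cap(Z-J_2)|$, where $Z=W-\sum_{3\le i\le D}b_i^{\sigma_i}$. Also $\mathbb E[\binom D2\mathbf 1\{Z\in\cdot\}]=\frac d2\rho$. By (5),

$$\Psi(Q_\varepsilon)=\frac{d\varepsilon^2}{32}\Big(\|P_Q\|^2-\langle P_Q,AP_Q\rangle\Big)+o(\varepsilon^2),$$

which is negative for small $\varepsilon$. ∎

**Lemma 6.** *If $\lambda(F)>1$ and $F(\{0\})>0$, then the hypothesis of Lemma 5 holds.*

*Proof.* Define $\rho_m,H_m,A_m$ like $\rho,H,A$, but with the extra factor $\mathbf 1\{\hat D\le m\}$. Let $w^*\le\infty$ be the essential supremum of $W$.

*Step 1: a growing function.* Since $H$ is self-adjoint and preserves nonnegativity, some $g\ge0$ satisfies $\langle g,Hg\rangle>\|g\|^2$. The left side depends only on the restriction of $g$ to $(0,w^*)$, because $\rho$ has no mass above $w^*$. By monotone convergence, we may take $g$ bounded and supported in $[2a,b]$, where $a>0$ and $a+b<w^*$, and choose $m$ so that $\langle g,H_mg\rangle>\|g\|^2$.

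The function $\chi(s,t)=g(s)\mathbf 1\{|s-t|<a\}$ is supported in $[a,a+b]^2$, and

$$\langle\chi,A_m\chi\rangle=2a\langle g,H_mg\rangle>2a\|g\|^2=\|\chi\|^2 .$$

The spectral theorem and Jensen's inequality give $\|A_m^k\chi\|\to\infty$.

*Step 2: domination by some $P_Q$.* Since $F=TF$,

$$\mathbb P(B>a+b)\ge\mathbb P(W>a+b)\,\mathbb E\big[F(\{0\})^{\hat D}\big]>0.$$

Choose $L$ with $\mathbb P(a+b<B\le L)>0$. Consider the pair that equals $(B_1,B_2)$ if both entries are at most $L$, and $(B_1,B_1)$ otherwise. Its law $Q_*$ belongs to $\mathcal Q$. On the support of $\chi$, the function $P_*=P_{Q_*}$ is at least $F(\{0\})\,\mathbb P(a+b<B\le L)>0$. As $A_m$ preserves nonnegativity, it follows that $\|A_m^kP_*\|\to\infty$.

*Step 3: an invariant cone.* We claim that the convex cone $\mathcal C=\{xP_Q:x\ge0,\ Q\in\mathcal Q\}$ is invariant under $A_m$. Given $Q\in\mathcal Q$, sample $W,\hat D,(B_i)$ and $\mathbf b\sim Q$ independently. With conditional probability $(\hat D/m)\mathbf 1\{\hat D\le m\}$, output

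$$\big((W-S_{\hat D-1}-b^+)_+,\ (W-S_{\hat D-1}-b^-)_+\big).$$

Otherwise output $(W-S_{\hat D})_+$ in both coordinates. Both marginals are $TF=F$, and the difference is bounded, so the output law $Q'$ lies in $\mathcal Q$. By (2), $P_{Q'}=A_mP_Q/m$. This proves the claim.

*Step 4: conclusion.* Put $x_k=\langle P_*,A_m^kP_*\rangle\ge0$. By Step 2, $x_{2k}\to\infty$. The function $P=A_m^kP_*+A_m^{k+1}P_*$ lies in $\mathcal C$, and

$$\langle P,A_mP\rangle-\|P\|^2=(x_{2k+2}+x_{2k+3})-(x_{2k}+x_{2k+1}).$$

This must be positive for some $k$. Since $\langle P,AP\rangle\ge\langle P,A_mP\rangle$, the lemma follows. ∎

It remains to treat the case $\lambda(F)>1$ and $F(\{0\})=0$. Here $\mathbb E\hat D>1$, and $W-S_{\hat D}$ is almost surely positive and has law $F$. In particular $B_1<W$ almost surely, so independence forces $B_1$ to be bounded. Conditioning on $W$ and $\hat D$ gives

$$\operatorname{Var}B\ge\mathbb E\hat D\cdot\operatorname{Var}B.$$

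Thus $B$ equals a constant $b>0$. Then $W=(\hat D+1)b$ almost surely, and independence forces both sides to be constant. So for some $r\ge3$ we have $W=rb$ and $D\in\{0,r\}$, with $\mathbb P(D=r)=d/r$.

Let $F'$ be uniform on $[0,2b]$. Under $F'$ we have $\mathbb E(B_1\wedge B_2)=2b/3$ and, by the strict Cauchy–Schwarz inequality,

$$\mathbb E(rb-S_r)_+=\tfrac12\mathbb E|rb-S_r|<\tfrac b2\sqrt{r/3}.$$

Therefore

$$\Phi(F')-\Phi(F)<\frac{db}2\Big(\frac1{\sqrt{3r}}-\frac13\Big)\le0 .$$

Proposition 4, applied with $b^+=b^-\sim F'$, completes the proof of Theorem 1(b). ∎

## 5. The stable case: proof of Theorem 1(a) and (c)

### 5.1 Messages with resampling

Let $\mathbb T$ be the Galton–Watson tree in which the root $o$ has offspring law $D$ and all other vertices have offspring law $\hat D$. Fix $\eta\in[0,1)$. Give the tree the following independent marks:

- each vertex $v$ has a weight $W_v$ and two labels $\xi(v^+),\xi(v^-)$, uniform on $(0,1)$;
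- each edge is *cut* with probability $\eta$;
- each directed edge has a variable $U_{u\to v}\sim F$.

We use two standard facts. First, the marked tree is unimodular [AL]. In particular, for every nonnegative isomorphism-invariant function $\psi$ of the marked tree and two vertices,

$$\mathbb E\sum_{u\sim o}\psi(o,u)=\mathbb E\sum_{u\sim o}\psi(u,o).\tag{6}$$

Second, $G_n$ converges locally in probability to $\mathbb T$ [H, Chapter 4]. So if $G_n$ receives the same independent marks, the vertex average of any bounded function of a marked ball of fixed radius converges in probability to its expectation on $\mathbb T$.

Define messages by $B^0_{u\to v}=U_{u\to v}$ and

$$B^{k+1}_{u\to v}=\begin{cases}U_{u\to v}&\text{if }uv\text{ is cut},\\ \big(W_u-\sum_{x\sim u,\,x\ne v}B^k_{x\to u}\big)_+&\text{otherwise}.\end{cases}$$

An *upward* message, from a child to its parent, depends only on that edge and the subtree below it. Since $TF=F$, it has law $F$, also conditionally on the edge being uncut.

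If all upward messages converge almost surely, then so do all messages, by induction on the distance from $o$. Suppose this holds. Denote the limits by $B_{u\to v}$, and put

$$\Delta_v=W_v-\sum_{u\sim v}B_{u\to v}.$$

On an uncut edge, $B_{v\to u}=(\Delta_v+B_{u\to v})_+$ and $B_{u\to v}=(\Delta_u+B_{v\to u})_+$. Hence

$$\begin{aligned}B_{v\to u}>B_{u\to v}&\ \Longrightarrow\ \Delta_v>0>\Delta_u,\\ B_{v\to u}=B_{u\to v}=t&\ \Longrightarrow\ \Delta_u,\Delta_v\le0,\text{ and both vanish if }t>0.\end{aligned}\tag{7}$$

Let $\Gamma$ be the graph formed by the vertices with $\Delta_v=0$ and the uncut edges between them. By (7), the two messages on an edge $e$ of $\Gamma$ have a common value $t_e$. For $\delta\ge0$, a *$\delta$-ray* is an infinite self-avoiding path $e_0,e_1,\dots$ in $\Gamma$ with $t_{e_j}>\delta$ for every even $j$.

### 5.2 From messages to an independent set

**Lemma 7.** *Suppose that almost surely the messages converge and there is no $\delta$-ray. Then for every $\varepsilon>0$, whp*

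$$\alpha_n/n\ge\Phi(F)-\tfrac32\eta d\,\mathbb EW-\tfrac12d\delta-\varepsilon .$$

*Proof.* *Resolving ties.* We first choose an independent set of $\Gamma$ that meets every edge with $t_e>\delta$. This is a 2-SAT problem, and we use its implication graph [APT].

Each vertex of $\Gamma$ has two literals, $v^+$ (chosen) and $v^-$ (not chosen). Write $\bar\ell$ for the negation of a literal $\ell$. For each edge $uv$ of $\Gamma$, draw arcs $u^+\to v^-$ and $v^+\to u^-$. If $t_{uv}>\delta$, also draw $u^-\to v^+$ and $v^-\to u^+$. Whenever $\ell\to\ell'$ is an arc, so is $\bar\ell'\to\bar\ell$.

Let $\mathcal R(\ell)$ be the set of literals reachable from $\ell$, including $\ell$ itself. This set is finite. Otherwise König's lemma would give an infinite directed path with no repeated literal. Signs alternate along such a path, so its projection to the tree never backtracks. Every step out of a negative literal uses an edge with $t_e>\delta$, so the projection would contain a $\delta$-ray.

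Put $h(\ell)=\sum_{\ell'\in\mathcal R(\ell)}\xi(\ell')$. Closed walks in a tree have even length, so $\bar\ell\notin\mathcal R(\ell)$. The labels are independent of the implication graph, so $h(\ell)\ne h(\bar\ell)$ almost surely. Declare $\ell$ true when $h(\ell)<h(\bar\ell)$. If $\ell$ is true and $\ell\to\ell'$, then

$$h(\ell')\le h(\ell)<h(\bar\ell)\le h(\bar\ell'),$$

so $\ell'$ is true. All the constraints are therefore satisfied.

*The weight on the tree.* Let $I$ consist of the chosen vertices of $\Gamma$ and all vertices with $\Delta_v>0$. By (7), no uncut edge has both ends in $I$, and every uncut edge satisfies

$$B_{u\to v}\mathbf 1\{v\in I\}+B_{v\to u}\mathbf 1\{u\in I\}\ge(B_{u\to v}\wedge B_{v\to u})-\delta .$$

Using (6), and then size-biasing and $TF=F$, we obtain

$$\begin{aligned}\mathbb E[W_o\mathbf 1\{o\in I\}]&=\mathbb E(\Delta_o)_++\mathbb E\sum_{u\sim o}B_{u\to o}\mathbf 1\{o\in I\}\\&\ge\mathbb E(\Delta_o)_++\frac12\,\mathbb E\sum_{u\sim o,\ uo\text{ uncut}}(B_{u\to o}\wedge B_{o\to u})-\frac{d\delta}2\\&=\mathbb E(W-S_D)_++\frac d2(1-\eta)\,\mathbb E(B_1\wedge B_2)-\frac{d\delta}2 .\end{aligned}$$

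Delete from $I$ all endpoints of cut edges. This gives an independent set $I'$ of $\mathbb T$, at an expected cost of at most $\eta d\,\mathbb EW$ at the root. Since $\mathbb EB\le\mathbb EW$,

$$\mathbb E[W_o\mathbf 1\{o\in I'\}]\ge\Phi(F)-\tfrac32\eta d\,\mathbb EW-\tfrac12d\delta .$$

*Transfer to $G_n$.* Membership in $I'$ is a measurable, isomorphism-invariant function of the rooted marked tree. By martingale convergence, it is approximated by rules that depend only on the marked ball of radius $R$, with error probability tending to zero as $R\to\infty$. By (6), the expected number of neighbours of $o$ at which the rule errs is $\mathbb E[D\,\mathbf 1\{\text{error at }o\}]$. This also tends to zero.

Accept a vertex if its ball of radius $R+1$ is a tree and the rule selects it but none of its neighbours. The accepted vertices form an independent set in any graph. On $\mathbb T$, the expected accepted weight at $o$ tends to $\mathbb E[W_o\mathbf 1\{o\in I'\}]$. Fix a large $R$, truncate the accepted weight at a large constant, and apply local convergence. ∎

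### 5.3 Verifying the hypotheses of Lemma 7

After an even number of initial edges is deleted, any $\delta$-ray moves away from the root. Write its edges as $e_j=v_jv_{j+1}$, with $v_{j+1}$ a child of $v_j$, and put $t_j=t_{e_j}$. Let $Z_j$ be $W_{v_j}$ minus the messages from the children of $v_j$ other than $v_{j+1}$. The condition $\Delta_{v_j}=0$ then reads

$$Z_j=t_{j-1}+t_j\qquad(j\ge1).\tag{8}$$

**Lemma 8.** *If $\beta:=(1-\eta)\lambda(F)<1$, then almost surely the messages converge and there is no $0$-ray.*

*Proof.* *Convergence.* For an upward message $B^k=B^k_{u\to v}$, put $g_k(t)=\mathbb P\big(t\in J(B^k,B^{k+1})\big)$. We have $g_0(t)\le2\,\mathbb P(B>t)$, so $g_0\in L^2(0,\infty)$.

If the edge is cut, then $B^{k+1}=B^{k+2}$. Otherwise, pass from $B^{k+1}$ to $B^{k+2}$ by replacing the children's messages $B_i^k$ with $B_i^{k+1}$, one at a time. By (2), for almost every $t>0$,

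$$\mathbf 1\{t\in J(B^{k+1},B^{k+2})\}\le\sum_{i\le\hat D}\mathbf 1\{V_i-t\in J(B_i^k,B_i^{k+1})\},$$

where $V_i=W_u-\sum_{j<i}B_j^{k+1}-\sum_{j>i}B_j^k$. The children's pairs are i.i.d., with both marginals equal to $F$. So, given $\hat D$, the variable $V_i$ is independent of the $i$-th pair and is distributed as $W-S_{\hat D-1}$. Hence $0\le g_{k+1}\le(1-\eta)Hg_k$ almost everywhere.

It follows that, for every $L$,

$$\mathbb E\big|(B^{k+1}\wedge L)-(B^k\wedge L)\big|=\int_0^Lg_k\le\sqrt L\,\beta^k\|g_0\| .$$

This is summable in $k$. Since $B^k\le\max(W_u,U_{u\to v})$, the messages converge almost surely.

*No rays.* Let $\mathcal A$ be the countable set of atoms of $F$. Given that an edge is uncut, its two messages are independent, and the upward one has law $F$. So almost surely every $t_e$ belongs to $\mathcal A$.

Consider the matrix

$$\Pi(s,t)=\rho(\{s+t\}),\qquad s\in\mathcal A\setminus\{0\},\ t\in\mathcal A .$$

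Its $\ell^2$ operator norm is at most $\lambda(F)$. To see this, take finitely supported nonnegative vectors $a,b$, and put $g=\sum_sa_s\mathbf 1_{(s-\varepsilon,s)}$ and $g'=\sum_tb_t\mathbf 1_{(t,t+\varepsilon)}$. For small $\varepsilon$,

$$\varepsilon\sum_{s,t}a_s\Pi(s,t)b_t\le\langle g,Hg'\rangle\le\lambda(F)\,\varepsilon\,\|a\|\,\|b\| .$$

Fix a non-root vertex $v_1$ and a value $t_0\in\mathcal A\setminus\{0\}$. Count the uncut descending paths $v_1,\dots,v_{k+1}$, together with values $t_1,\dots,t_k\in\mathcal A$ that are positive at even indices, such that (8) holds for $j\le k$ and $B_{v_{k+1}\to v_k}=t_k$. By independence of disjoint subtrees, the expected count is

$$(1-\eta)^k\sum_{t_1,\dots,t_k}\Big(\prod_{j=1}^k\rho(\{t_{j-1}+t_j\})\Big)F(\{t_k\}).$$

The sum is one coordinate of an alternating product $\Pi\,\Pi^{\mathsf T}\Pi\cdots$ of $k$ matrices, applied to a vector of $\ell^2$ norm at most 1. The expected count is therefore at most $\beta^k$, which tends to zero. A countable union over $v_1$ and $t_0$ rules out $0$-rays. ∎

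**Proof of Theorem 1(a).** If $\lambda(F)\le1$, then Lemmas 7 and 8 apply with $\delta=0$ and every $\eta\in(0,1)$. Together with Proposition 4 for $b^+=b^-\sim F$, they give $\alpha_n/n\to\Phi(F)$.

Now let $W$ be atomless, and let $I_n$ be the optimal set. Apply Proposition 4 to the weights $(W+s)_+$, still with $b^+=b^-\sim F$. For each fixed real $s$ and each $\varepsilon>0$, whp

$$\frac{\alpha_n+s\,\#I_n}n\le\mathbb E(W+s-S_D)_++\frac d2\,\mathbb E(B_1\wedge B_2)+\varepsilon .$$

Since $\mathbb P(W=S_D)=0$, the right side is $\Phi(F)+s\,\mathbb P(W>S_D)+o(s)+\varepsilon$ as $s\to0$. Taking small $s$ of both signs gives $\#I_n/n\to\mathbb P(W>S_D)$. ∎

**Remark.** In the stable case, the proof shows that a randomized rule of bounded radius comes within $\varepsilon n$ of the optimum. In the unstable case, we may take any $\eta\in(1-1/\lambda(F),1)$. So the error of the formula is at most $\frac32d\,\mathbb EW\,(1-1/\lambda(F))$.

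**Proof of Theorem 1(c).** Take $\eta=0$. Fix an upward edge $e$ and an even $k\ge2$. Run the recursion up to $e$ from arbitrary nonnegative inputs on the edges $k$ levels below $e$. Each step reverses order. So the output lies between the values $\underline B^k$ and $\overline B^k$ obtained from all inputs $0$ and all inputs $\infty$, respectively.

Along even $k$, the sequence $\underline B^k$ increases and the finite sequence $\overline B^k$ decreases. By continuity of $T$, the laws of both limits are fixed by $T^2$, so they coincide. Hence $\overline B^k-\underline B^k\to0$ almost surely. In particular, the messages converge.

Suppose that a descending $\delta$-ray with $\delta>0$ starts at $e=e_0$. Use the limiting messages as inputs at an even level $k$, but lower the input on $e_k$ by $\delta$. By (8), and because $t_j>\delta$ for even $j$, the message on $e_j$ becomes $t_j-(-1)^j\delta$. Thus $\overline B^k-\underline B^k\ge\delta$ for every even $k\ge2$, an event of probability zero.

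Lemma 7 therefore applies with $\eta=0$ and every $\delta>0$. It gives $\alpha_n/n\ge\Phi(F)-\varepsilon$ whp for every $\varepsilon>0$. By part (b), $\lambda(F)\le1$. ∎

## 6. The explicit cases

**Proof of Corollary 2.** If $W'$ is an independent copy of $W$, then in all the listed cases

$$\mathbb P(W>W')=1-1/\theta,\qquad\mathbb E(W\wedge W')=\mathbb EW/\theta .$$

For $0\le q\le1/\theta$, let $F_q=(1-\theta q)\delta_0+\theta q\,\mathrm{Law}(W)$. Under $F_q$, memorylessness gives $\mathbb P(W>S_k)=(1-q)^k$. Given this event, $W-S_k$ is distributed as $W$. Therefore

$$TF_q=F_{\zeta(q)},\qquad\zeta(q)=\hat\varphi(1-q)/\theta,\qquad\Phi(F_q)=\mathbb EW\big(\varphi(1-q)+d\theta q^2/2\big).$$

The map $\zeta$ is continuous and nonincreasing, so it has a unique fixed point $q$. On $(0,\infty)$, the measure $\rho$ equals $\hat\varphi'(1-q)\,\mathrm{Law}(W)$.

The function $g(t)=\mathbb P(W>t)$, $t>0$, lies in $L^2$ and is positive on $(0,w^*)$. By memorylessness, for almost every $t>0$,

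$$\mathbb Eg(W-t)=g(t)\,\mathbb P(W'\ge W)=g(t)/\theta.$$

So $g$ is a positive eigenfunction of $H$ on $(0,w^*)$, and Schur's test gives $\lambda(F_q)=\hat\varphi'(1-q)/\theta$. Now apply Theorem 1.

For Poisson degrees, $\lambda=cq$ and $\lambda e^\lambda=c/\theta$. So $\lambda\le1$ exactly when $c\le\theta e$.

For degree $r$, we have $\lambda=(r-1)q/(1-q)$. So $\lambda\le1$ exactly when $q\le1/r$, that is, when $\theta\ge r(1-1/r)^{r-1}$. The right side equals $1,\ 4/3,\ 27/16,\ 256/125$ for $r=2,3,4,5$, and it exceeds $r/e>2$ for $r\ge6$. ∎

**Proof of Example 3.** Here $d=110$ and

$$\zeta(q)=\frac{(1-q)^{19}+10(1-q)^{199}}{22}.$$

Direct evaluation gives $0.028<\zeta(0.028)<0.0281$, so the fixed point $q$ lies in $(0.028,\,0.0281)$. Since $|\zeta'|$ is decreasing,

$$\lambda(F_q)=|\zeta'(q)|\le|\zeta'(0.028)|<0.85 .$$

By Corollary 2,

$$\alpha_n/n\to\tfrac12(1-q)^{20}+\tfrac12(1-q)^{200}+110q^2=0.371\ldots$$

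On the other hand, $\zeta(0.001)>0.4$ and $\zeta(0.4)<0.001$. So $\zeta\circ\zeta$ maps $[0,0.001]$ into itself and has a fixed point $q'$ there. The laws $F_{q'}$ and $F_q$ are distinct fixed points of $T^2$. ∎
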